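\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\res}{res}

\title{Subelliptic estimates for involutive systems of complex vector fields: the general case of corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a single complex vector field, subellipticity is characterized by the theorem of Egorov and H\"ormander. For $n$ commuting complex vector fields in $n+1$ variables, the examples of Journ\'e and Tr\'epreau ruled out the expected analogue, and Derridj and Helffer gave sufficient conditions for certain tube systems. We give a necessary and sufficient condition, which also determines the optimal exponent, for every such system with $C^\infty$ coefficients. The system need not be of tube type, analytic, or locally integrable. The condition asks for one escaping curve from each point. When the system has a polynomial first integral, we deduce that the optimal exponent is a computable semialgebraic function of the coefficients. We also show that a locally integrable system which satisfies an a priori estimate with some finite loss satisfies one with any loss greater than $(n-1)/4$. The examples of Journ\'e and Tr\'epreau are therefore the worst possible.
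\end{abstract}

\section{Introduction and main results}
\subsection{Preliminaries}
Near the origin of $\R^n_t\times\R_x$, consider vector fields with complex $C^\infty$ coefficients
\begin{equation}\label{sys}
L_j=\frac{\pa}{\pa t_j}+a_j(t,x)\frac{\pa}{\pa x}\,,\qquad [L_j,L_k]=0\,,\qquad j,k=1,\dots,n\,.
\end{equation}
Every involutive structure of corank one has local generators of this form. Let $\widehat u$ be the Fourier transform in $x$ and $\|\cdot\|$ the $L^2$ norm. For $0<\sigma\le1$, the system is \emph{$\sigma$-subelliptic in $\{\xi>0\}$} if, for some neighborhood $\omega$ of $0$,
\begin{equation}\label{sub}
\int_{\xi>0}\xi^{2\sigma}|\widehat u(t,\xi)|^2\,dt\,d\xi\le C\left(\|Lu\|^2+\|u\|^2\right),\qquad\forall u\in C_0^\infty(\omega)\,.
\end{equation}
We write $\sigma_+$ for the supremum of these $\sigma$, and $\sigma_+=0$ if there is none. Changing $x$ into $-x$ gives the corresponding notion in $\{\xi<0\}$. The two estimates together are equivalent to $\|u\|_{H^\sigma}\le C(\|Lu\|+\|u\|)$, so we only discuss \eqref{sub}.

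The system is \emph{locally integrable} if, in suitable coordinates, it has a first integral
\begin{equation}\label{first}
Z=x-i\varphi(t,x)\,,\qquad\text{that is}\qquad a_j=\frac{i\,\pa_{t_j}\varphi}{1-i\,\pa_x\varphi}\,,
\end{equation}
with $\varphi$ real. It is a \emph{tube} if $\varphi$ does not depend on $x$.

For $n=1$ the problem is settled by the Egorov--H\"ormander theorem \cite[Chapter 27]{Ho}. For $n>1$ the study of tubes goes back to Tr\`eves \cite{Tre}. Maire \cite{Ma} proved that an analytic tube is hypoelliptic exactly when $\varphi$ has no local extremum. His inequality involves a supremum in $t$, and converting it directly into an $L^2$ estimate costs $n/2$ derivatives. Journ\'e and Tr\'epreau \cite{JT} then found polynomial tubes which are hypoelliptic and not subelliptic, with a loss arbitrarily close to $(n-1)/4$.

On the positive side, maximal estimates, which are stronger than \eqref{sub}, are studied in \cite{HNo,HNi}. Derridj \cite{De} proved that a tube is subelliptic if there is a family of escaping curves along which $\varphi$ grows at a definite rate and whose Jacobian is bounded below. Derridj and Helffer \cite{DH,DH2} constructed such families for classes of quasihomogeneous $\varphi$ with $n=2$, and identified the control of the Jacobian as the main difficulty. We know of no published characterization for $n>1$.

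\subsection{The main results}
Our criterion involves two objects: frozen potentials, and a function which takes the place of the Jacobian.

\paragraph{Frozen potentials.}
Choose a smooth function $Z(t,x;t_0)$ such that $\re\pa_xZ>0$ and each $L_jZ$ vanishes to infinite order on $\{t=t_0\}$. A Borel sum of $\sum_\alpha(t_0-t)^\alpha L^\alpha x/\alpha!$ has these properties. For $p=(t_0,x_0)$, define $x_p(t)$ and $\varphi_p(t)$ near $t_0$ by
\begin{equation}\label{frozen}
Z(t,x_p(t);t_0)=\re Z(p;t_0)-i\varphi_p(t)\,,\qquad x_p(t),\ \varphi_p(t)\in\R\,.
\end{equation}
In the case \eqref{first} we take $Z=x-i\varphi$, and then $\varphi_p=\varphi(\cdot,x_0)$.

\paragraph{The Jacobian.}
Let $\B$ be the closed unit ball of $\R^n$. Let $\mathcal P_d$ be the set of real polynomials $P$ of degree at most $d$ with $|P(0)|\le2$ and $|\nabla P|\le1$ on $2\B$. For $P\in\mathcal P_d$ and $0<\eps<1$, consider in $\R^n_t\times\R_y$ the set
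\[
X=\{y=P(t)\}\cup\{y=0\}\cup\{y=\eps\}\cup\{|t|=1\}\cup\{(0,3)\}\,.
\]
We fix a family of uniformly Lipschitz stratifications $S_0\subset\dots\subset S_n=X$ which is semialgebraic over $\mathbb Q$ in $(P,\eps)$ (see Section \ref{s3}). For $t\in\B$ we put $\widehat t=(t,P(t))$ and
\begin{equation}\label{defJ}
d_j(t)=\dist(\widehat t,S_{j-1})\,,\qquad \rho_j=d_j+\eps\,,\qquad J=\rho_1\cdots\rho_n\,.
\end{equation}
Throughout, $\lambda$ is a large frequency and
\begin{equation}\label{param}
R=(n+3)\log\lambda\,,\qquad \eps=4R/\lambda\,.
\end{equation}
We set
\[
h=\max(-1,\min(1,P/\eps))\,,\qquad w=e^{4Rh}\,,\qquad V=J^{1/2}w\,,
\]
so that $V=J^{1/2}e^{\lambda P}$ where $|P|\le\eps$. An \emph{escaping curve} is a rectifiable path in $\B$ which ends in
\[
\mathcal T=\{t\in\B\,;\ |t|=1\text{ or }P(t)\ge\eps\}\,.
\]
With $\mathcal E=\{t\in\B\,;\ |P(t)|\le\eps/2\}$, the cost of escape is
\begin{equation}\label{defD}
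D(P,\lambda)=\sup_{t\in\mathcal E}\ \inf_\gamma\int_\gamma\frac{V(t)}{V(\gamma)}\,|d\gamma|\,,
\end{equation}
where $\gamma$ runs over the escaping curves issued from $t$. We put $D=0$ if $\mathcal E$ is empty.

Finally, let $P_{p,r,c}$ be the Taylor polynomial of degree $d$ at $t=0$ of
$\varphi_p(t_0+rt)-\varphi_p(t_0)-c$. It belongs to $\mathcal P_d$ if $|c|\le2$ and $r$ is small.

\begin{assumption}[$H(s)$]
There exist $\eta,\nu>0$ such that, for all large $\lambda$,
\[
D(P_{p,\lambda^{-s},c}\,,\lambda)\le\lambda^{-\eta}\,,\qquad\forall\,|p|\le\nu\,,\ \forall\,|c|\le2\,.
\]
\end{assumption}

\begin{theorem}\label{main}
Let $0<s<1$ and $d\ge1/s$. For any system \eqref{sys}, one has $\sigma_+>s$ if and only if $H(s)$ holds. In particular, the system is subelliptic in $\{\xi>0\}$ if and only if $H(s)$ holds for some such $s$ and $d$.
\end{theorem}

For polynomial data the criterion reduces to finitely many algebraic conditions.

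\begin{theorem}\label{alg}
For the systems \eqref{first} with $\varphi(t,x)$ a polynomial of degree at most $d$, the exponent $\sigma_+$ is a semialgebraic function, defined over $\mathbb Q$, of the coefficients of $\varphi$. A formula for its graph can be computed from $n$ and $d$. In particular, if $\varphi$ has algebraic coefficients, $\sigma_+$ is an algebraic number, and an algorithm computes it and decides subellipticity.
\end{theorem}

The last theorem describes what is left when subellipticity fails.

\begin{theorem}\label{loss}
Consider \eqref{first}, with $\varphi$ smooth near the closure of $B\times I$, where $B$ is an open ball and $I$ a bounded open interval. The following are equivalent.
\begin{enumerate}
\item[(i)] For each $x\in I$ and each nonempty compact $K\subset B$, the maximum and the minimum of $\varphi(\cdot,x)$ over $K$ are attained on $\pa K$.
\item[(ii)] For each $\omega\Subset B\times I$ there are $m,C$ with $\|u\|_{H^{-m}}\le C\|Lu\|_{H^m}$ on $C_0^\infty(\omega)$.
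\item[(iii)] For each $\omega\Subset B\times I$ and each $\rho>\frac{n-1}4$ there is $C$ with $\|u\|_{H^{-\rho}}\le C\|Lu\|$ on $C_0^\infty(\omega)$.
\end{enumerate}
\end{theorem}

\begin{remarks}~
\begin{enumerate}
\item The ratio $J(\gamma)/J(t)$ plays the role of the Jacobian in Derridj's condition. It may be small, provided the curve is short or the potential has grown. Curves issued from different points need not be related in any way.
\item The validity of $H(s)$ does not depend on $Z$, on $d\ge1/s$ or on the stratification, by Theorem \ref{main}. Theorem \ref{freeze} below gives a spectral criterion which also covers the endpoint $\sigma=\sigma_+$.
\item By \cite{JT}, the number $(n-1)/4$ cannot be lowered for $n\ge2$. Condition (i) is a form of the condition for local solvability in top degree of Cordaro and Hounie \cite{CH}, and the new point is the exponent in (iii). By duality, $\sum{}^tL_jv_j=f$ has a solution in $L^2(\omega)$ whenever $f\in H^\rho$ with $\rho>(n-1)/4$.
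\end{enumerate}
\end{remarks}

\paragraph{Organization of the paper.}
Section \ref{s2} reduces \eqref{sub} to weighted Poincar\'e inequalities for the $\varphi_p$. Section \ref{s3} develops the geometry attached to the stratification, and Section \ref{s4} proves Theorem \ref{main}. In Section \ref{s5} we show that escaping curves can be taken of bounded complexity, which leads to Theorem \ref{alg} in Section \ref{s6}. Section \ref{s7} proves Theorem \ref{loss}, independently of the other theorems. An extension lemma for vector fields is proved in the appendix.

\section{Reduction to the frozen potentials}\label{s2}
\subsection{The statement}
For a ball $B\subset\R^n$ and a real function $\psi$, let $A(\psi,B)$ be the best constant in
\begin{equation}\label{poinc}
\|e^\psi f\|\le A\,\|e^\psi\nabla f\|
\end{equation}
for Lipschitz $f$ with compact support in the interior of $B$. Thus $A^{-2}$ is the lowest Dirichlet eigenvalue of the Witten Laplacian $-\Delta+|\nabla\psi|^2+\Delta\psi$.

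\begin{theorem}\label{freeze}
Let $0<s<\sigma\le1$. The system \eqref{sys} is $\sigma$-subelliptic in $\{\xi>0\}$ if and only if
\begin{equation}\label{fr}
A\big(\lambda\varphi_p,B(t_0,\lambda^{-s})\big)\le C\lambda^{-\sigma}
\end{equation}
uniformly for $p=(t_0,x_0)$ near $0$ and $\lambda$ large.
\end{theorem}

For tubes this amounts to a Fourier transform in $x$ (see \cite{HNi}). In general, $x$ can only be frozen on intervals of length close to $1/\lambda$, and ordinary cutoffs at this scale produce commutators which are too large. We use Gaussians in $Z$ instead, as in \cite{BCT}. At this scale they are under control only while $\varphi_p$ stays in a very short interval. So we first show that \eqref{poinc} can be localized in the values of $\psi$.

\subsection{Localization in the values of the potential}
Let $A'(\psi,B)\le A(\psi,B)$ be the best constant in \eqref{poinc} for those $f$ which are supported in some slab $\{|\psi-c|\le2R\}$.

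\begin{lemma}\label{window}
Let $B$ have radius in $[4/\lambda,1]$. Suppose that $|\nabla\psi|\le C_0\lambda$ on $B$ and that $A'=A'(\psi,B)\le1$. Let $c\in\R$ and $\Sigma_k=\{|\psi-c|\le kR\}$. For large $\lambda$ and $f$ supported in $\frac12B$,
\begin{equation}\label{win}
\|e^\psi f\|_{\Sigma_1}\le C(A'+\lambda^{-1})\|e^\psi\nabla f\|_{\Sigma_3}+C\lambda^{-2}\|e^\psi f\|_{\Sigma_3}\,,
\end{equation}
with $C=C(n,C_0)$. Consequently $A(\psi,\frac12B)\le C(A'+\lambda^{-1})$.
\end{lemma}

\begin{proof}
Take $c=0$, and let $f_1$ be the mollification of $|f|$ at scale $1/\lambda$. Since $\psi$ has bounded oscillation at this scale,
\[
\lambda\|e^\psi(|f|-f_1)\|_{\Sigma_1}+\|e^\psi\nabla f_1\|_{\Sigma_2}\le C\|e^\psi\nabla f\|_{\Sigma_3}\,,
\]
and $e^\psi f_1\le M:=C\lambda^{n/2}\|e^\psi f\|_{\Sigma_3}$ on $\Sigma_2$. Put
\[
f_2=\min\big((f_1-Me^{1-2R})_+\,,\,Me^R\big)\,.
\]
Then $|\nabla f_2|\le|\nabla f_1|$, and $f_2=0$ where $2R-1\le\psi\le2R$. On $\Sigma_1$ we have $0\le e^\psi(f_1-f_2)\le Me^{1-R}$.

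Let $\chi$ be $1$-Lipschitz, supported in $[-2R,2R]$ and equal to $1$ on $[1-2R,2R-1]$. The function $f_2\nabla(\chi\circ\psi)$ vanishes outside $\{\psi\le1-2R\}$, so its product with $e^\psi$ is at most $C\lambda Me^{-R}$. Applying the definition of $A'$ to $(\chi\circ\psi)f_2$ gives
\[
\|e^\psi f_2\|_{\Sigma_1}\le CA'\big(\|e^\psi\nabla f\|_{\Sigma_3}+\lambda Me^{-R}\big)\,.
\]
As $\lambda^{1+n/2}e^{-R}\le\lambda^{-2}$, this proves \eqref{win}. For the last assertion, square \eqref{win}, integrate in $c$ and absorb the last term.
\end{proof}

\subsection{Wave packets}
Put $r=\lambda^{-s}$, $K=\lambda^{s/4}$ and $\mu=\lambda/K$. Let $b\in\R$ and let $\xi$ be comparable to $\lambda$. With $Z=Z(\cdot\,;t_0)$, $\zeta=\pa_xZ(p)$ and $\kappa_p=\re(1/\zeta)>0$, define
\[
W=\zeta^{-1}\big(Z-\re Z(p)+ib\big)\,,\qquad y=x-x_p(t)\,,
\]
\[
W_0(t)=W|_{y=0}=-i\zeta^{-1}(\varphi_p-b)\,,\qquad \psi=\re(i\xi W_0)=\xi\kappa_p(\varphi_p-b)\,.
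\]
Fix an even $\chi\in C_0^\infty(]-1,1[)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$, and set
\[
g^\pm=\chi(\mu y/R)\,e^{\pm i\xi W-\mu^2W^2/2}\,,\qquad G(y)=\chi(\mu y/R)\,e^{-\mu^2y^2/2}\,.
\]
We claim that, uniformly on $\{|t-t_0|\le2r,\ |\psi|\le3R\}$,
\begin{equation}\label{packet}
g^\pm=e^{\pm i\xi(W_0+y)}\,G(y)\,\big(1+O(R^2/K)\big)\,,\qquad L_jg^\pm=O(\lambda^{-\infty})\,.
\end{equation}
Indeed $r=K^{-4}$, and $|y|\le R/\mu\le RK^{-3}$ on the support of $g^\pm$. Hence
\[
\pa_xW=1+O(RK^{-3})\,,\qquad W=W_0+y\,\big(1+O(RK^{-3})\big)\,.
\]
Moreover $\xi|y|\le CRK$ and $\mu|W_0|\le CR/K$. This gives the first formula. For the second, $L_jW=O(r^\infty)$, $e^{3R}$ is a power of $\lambda$, and the exponential is $O(e^{3R-R^2/8})$ where the cutoff is differentiated.

\subsection{The proof}
\paragraph{Necessity.}
Take $\xi=\lambda/\kappa_p$, so that $\psi=\lambda(\varphi_p-b)$. Let $f$ be supported in $B(t_0,2r)\cap\{|\psi|\le2R\}$. By density, \eqref{sub} applies to $u=fg^+$. By \eqref{packet},
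\[
\|u\|\asymp\mu^{-1/2}\|e^\psi f\|\,,\qquad\|Lu\|\le C\mu^{-1/2}\big(\|e^\psi\nabla f\|+\|e^\psi f\|\big)\,.
\]
Up to $o(\|u\|)$, the function $u$ equals $fe^{i\xi(W_0+y)}G(y)$. Since $\|G'\|\le C\mu\|G\|$ and $\mu=o(\lambda)$, all but a fraction $o(1)$ of its Fourier mass lies in $[\xi/2,\infty[$. So \eqref{sub} yields $A'(\lambda\varphi_p,B(t_0,2r))\le C\lambda^{-\sigma}$, and Lemma \ref{window} gives \eqref{fr}.

\paragraph{Sufficiency.}
Assume \eqref{fr} for $|t_0|,|x_0|<4\nu$, with $\nu$ small. Away from this region, we modify the $a_j$ to make them compactly supported in $\R^{n+1}$. Let $v(t,x)$ be a Schwartz function with $t$-support in $B(t_0,c_0r)$, where $c_0$ is a small constant, and with $x$-spectrum in $[\lambda,4\lambda]$. We first prove
\begin{equation}\label{piece}
\|v\|\le C\lambda^{-\sigma}\|Lv\|+C\|v\|_{\{|x|>2\nu\}}\,.
\end{equation}
Define
\[
Tv(t)=\mu^{1/2}\int g^-v\,\pa_xW\,dx\,,
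\]
\[
\mathcal Gv(t,x',\xi)=\mu^{1/2}\int e^{-i\xi(x-x')}G(x-x')\,v(t,x)\,dx\,.
\]
Here $Tv$ depends on the parameters $(x_0,\xi,b)$. For $F$ compactly supported in $x$, an integration by parts gives
\begin{equation}\label{commute}
\pa_{t_j}\int F\,\pa_xW\,dx=\int\big(L_jF\,\pa_xW+F\,\pa_xL_jW\big)\,dx\,.
\end{equation}
Together with \eqref{packet}, this shows that on $\{|\psi|\le3R\}$
\begin{align}
\pa_{t_j}Tv&=TL_jv+O(\lambda^{-\infty})\|v(t,\cdot)\|\,,\label{T1}\\
\big|e^{i\xi W_0}Tv-\mathcal Gv(t,x_p(t),\xi)\big|&\le CR^2K^{-1}\mu^{1/2}\,(G*|v|)(t,x_p(t))\,.\label{T2}
\end{align}
Introduce the averaged norms
\[
\mathcal N_k(v)^2=\frac1R\int_{-4\nu}^{4\nu}\int_{\lambda/2}^{8\lambda}\int_\R\|e^\psi Tv\|^2_{\{|\psi|\le kR\}}\ \xi\kappa_p\,db\,d\xi\,dx_0\,.
\]
For fixed $(t,x_0,\xi)$, the set $\{|\psi|\le kR\}$ has measure $2kR$ for $\xi\kappa_p\,db$. The map $x_0\mapsto x'=x_p(t)$ has derivative $1+O(r)$, and its range contains $[-3\nu,3\nu]$. By Young's inequality, the norm of the right side of \eqref{T2} in $L^2(dt\,dx'\,d\xi)$, with $\lambda/2\le\xi\le8\lambda$, is at most $CR^2K^{-1/2}\|v\|=o(\|v\|)$.

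By Plancherel's theorem, $\|\mathcal Gv\|\asymp\|v\|$. Hence $\mathcal N_3(v)\le C\|v\|$. This bound does not use the spectral assumption, so it also holds for $L_jv$. Under the spectral assumption, the region $\xi\notin[\lambda/2,8\lambda]$ contributes $o(\|v\|)$ to $\|\mathcal Gv\|$, because $\mu=o(\lambda)$. The region $|x'|>3\nu$ contributes at most $C\|v\|_{\{|x|>2\nu\}}$. Therefore
\[
\|v\|\le C\mathcal N_1(v)+C\|v\|_{\{|x|>2\nu\}}\,.
\]
For $c_0$ small, \eqref{fr} at the frequency $\xi\kappa_p$ gives $A(\psi,B(t_0,2c_0r))\le C\lambda^{-\sigma}$. We apply \eqref{win} to $f=Tv$, use \eqref{T1}, and integrate the squares in the parameters. This gives
\[
\mathcal N_1(v)\le C\lambda^{-\sigma}\sum_j\mathcal N_3(L_jv)+o(\|v\|)\,,
\]
and \eqref{piece} follows.

Now let $u$ be supported in $\{|t|,|x|<\nu\}$. Let $u_\lambda$, $\lambda=2^k$, be its Littlewood--Paley pieces in $x$ with spectrum in $[\lambda,4\lambda]$. The usual commutator and kernel estimates give
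\[
\sum_\lambda\|Lu_\lambda\|^2\le C(\|Lu\|^2+\|u\|^2)\,,\qquad\|u_\lambda\|_{\{|x|>2\nu\}}=O(\lambda^{-\infty})\|u\|\,.
\]
Take a partition $\sum\beta_l(t)^2=1$ by functions supported in balls of radius $c_0r$, with $\sum|\nabla\beta_l|^2\le C\lambda^{2s}$. Apply \eqref{piece} to each $\beta_lu_\lambda$ and sum the squares:
\[
\lambda^{2\sigma}\|u_\lambda\|^2\le C\|Lu_\lambda\|^2+C\lambda^{2s}\|u_\lambda\|^2+O(\lambda^{-\infty})\|u\|^2\,.
\]
Since $s<\sigma$, the middle term is absorbed. Summing over $\lambda$ gives \eqref{sub}.\qed

\section{Stratified structure}\label{s3}
In Sections \ref{s3} to \ref{s5}, $P\in\mathcal P_d$ and $\lambda$ is large. Constants in statements about $P$ depend only on $n$, $d$ and the chosen family of stratifications.

\subsection{Stratified geometry}
We call a set or a function \emph{tame} if it is semialgebraic and the number and degrees of the polynomials describing it are bounded by such a constant. A \emph{tame curve} is a compact connected tame set of dimension at most $1$. We use two standard facts \cite{BPR,YC}.
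\begin{enumerate}
\item[(F1)] A tame set has boundedly many connected components. Two points of one component lie on a tame curve contained in it.
\item[(F2)] In a ball of radius $\varrho$, a tame set of dimension at most $j$ is covered by $C(\varrho/\varrho')^j$ balls of radius $\varrho'\le\varrho$, and a tame curve has length at most $C\varrho$.
\end{enumerate}
By (F2), if $\Gamma\subset\B$ is a tame curve and $F$ is a tame finite set, then
\begin{equation}\label{log}
\int_\Gamma\frac{|dt|}{\dist(t,F)+\varrho}\le C|\log\varrho|\,,\qquad0<\varrho\le\tfrac12\,.
\end{equation}

Lipschitz stratifications were introduced by Mostowski \cite{Mo}. We need the uniform version of Halupczok and Yin \cite[Theorem 1.3.5 and Definition 1.3.3 (3)]{HY}, which gives the following.

\begin{theorem}[Halupczok--Yin]\label{HYth}
There are closed sets $S_0\subset\dots\subset S_n=X$, forming a family in $(P,\eps)$ which is semialgebraic over $\mathbb Q$, and a constant $C$ independent of $(P,\eps)$, with the following properties. The set $\mathring S_k=S_k\setminus S_{k-1}$ is empty or a $C^1$ manifold of dimension $k$. For $a\in\mathring S_k$, let $\Pi_a$ be the orthogonal projection on $T_a\mathring S_k$. Put $a^0=a$ and, if $a^m\in\mathring S_e$ with $e\ge1$, let $a^{m+1}$ be a point of $S_{e-1}$ nearest to $a$. Then
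\begin{align}
\|(1-\Pi_a)\Pi_{a^1}\cdots\Pi_{a^m}\|&\le C\,|a-a^1|/|a-a^{m+1}|\,,\label{m1}\\
\|(\Pi_a-\Pi_b)\Pi_{a^1}\cdots\Pi_{a^m}\|&\le C\,|a-b|/|a-a^{m+1}|\,,\label{m2}
\end{align}
for all $m\ge0$ such that $a^{m+1}$ is defined and all $b\in\mathring S_k$ with $|a-b|\le|a-a^1|$.
\end{theorem}

The isolated point $(0,3)$ of $X$ lies in $S_0$. So on $\B$ we have $C\ge d_1\ge\dots\ge d_n$. We also put $d_{n+1}=0$ and $\rho_{n+1}=\eps$.

\begin{lemma}\label{vol}
$\int_\B J^{-1}\,dt\le CR^n$.
\end{lemma}

\begin{proof}
Let $r_1\ge\dots\ge r_n$, and consider the points $\widehat t$ such that $\rho_j(t)\le r_j$ for all $j$. They are covered by $Cr_1\cdots r_{j-1}/r_j^{j-1}$ balls of radius $r_j$. For $j=1$ this holds because $S_0$ is tame and finite. One passes from $j$ to $j+1$ by applying (F2) to $S_j$ in the double of each ball. Taking $j=n$, we see that these $t$ form a set of measure at most $Cr_1\cdots r_n$. It remains to sum over the $O(R^n)$ dyadic values of $(\rho_1,\dots,\rho_n)$.
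\end{proof}

\subsection{Stratified dynamics}
A Lipschitz vector field $v$ on $\R^{n+1}$ is \emph{admissible} if it is tangent to every $\mathring S_k$. In particular it vanishes on $S_0$. We write $e^v$ for its time one map.

By uniqueness of trajectories and induction on $k$, the flow of $v$ preserves each $S_k$. The field is tangent to each of the four smooth hypersurfaces in $X$ on a dense subset, hence everywhere. So the flow preserves these hypersurfaces too. Through $t\mapsto\widehat t$, it acts on $\B$ and preserves $\mathcal T$. If $v$ is $\theta$-Lipschitz, its last component is at most $\theta|y|$ in size. Hence $|\dot P|\le\theta|P|$ and $|\dot h|\le\theta$ along trajectories. It follows that
\begin{equation}\label{inv}
\begin{gathered}
\text{if }\operatorname{Lip}(v)\le C/R\text{, then }e^v\text{ is uniformly bi-Lipschitz on }\B\,,\\
\text{and it changes }\rho_j\,,\ w\text{ and }V\text{ by bounded factors.}
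\end{gathered}
\end{equation}
These functions also change by bounded factors over distances $O(\eps/R)$.

The next lemma is proved in the appendix.

\begin{lemma}\label{frame}
Let $q\in\B$, $1\le j\le n$ and $\delta=d_j(q)>0$. There are admissible $C$-Lipschitz fields $v_1,\dots,v_j$ which vanish on $S_{j-1}$ and such that the vectors $v_i(\widehat q)/\delta$ are orthonormal.
\end{lemma}

We call them a \emph{$j$-frame at $q$}, and write $\alpha\cdot v=\sum\alpha_iv_i$. Let $c_1$ be a small constant. Suppose that $|a-\widehat q|\le c_1\delta$, that $|\alpha|,|\alpha'|\le c_1$, and that $v_0$ is a $c_1$-Lipschitz field vanishing on $S_{j-1}$. Then
\begin{equation}\label{ode}
\big|e^{v_0+\alpha\cdot v}a-e^{v_0+\alpha'\cdot v}a-(\alpha-\alpha')\cdot v(\widehat q)\big|\le\tfrac12\,\delta\,|\alpha-\alpha'|\,.
\end{equation}
Indeed, both trajectories stay within $Cc_1\delta\le\delta/4$ of $\widehat q$. Their difference is $O(\delta|\alpha-\alpha'|)$ by Gronwall's lemma. Its time derivative is therefore $(\alpha-\alpha')\cdot v(\widehat q)+O(c_1\delta|\alpha-\alpha'|)$.

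We now construct a random homeomorphism which spreads each point $t$ over a volume of about $J(t)$. It will turn a single curve into a family with controlled Jacobian.

\begin{proposition}\label{random}
Let $0<\theta\le1/R$. There is a random map $H=H_n\circ\dots\circ H_1$, where each $H_j$ is the time one map of an admissible $C\theta$-Lipschitz field, with the following property. If $z$ is independent of $H$ and uniform in $B(0,\theta\eps)$, then for each $t\in\B$ the law of $H(t)+z$ has density at most $C\theta^{-C}/J(t)$.
\end{proposition}

\begin{proof}
Fix $j$. Choose a maximal family of points $q\in\B$ with $d_j(q)\ge\eps$ such that the balls $B(\widehat q,c_1d_j(q)/4)$ are disjoint. Every $t$ with $d_j(t)\ge\eps$ then satisfies $|\widehat t-\widehat q|\le c_1d_j(q)$ for some $q$. The balls $B(\widehat q,d_j(q)/2)$ have bounded overlap. Let $\chi_q$ be a $C/d_j(q)$-Lipschitz cutoff, supported in this ball and equal to $1$ on the ball of half the radius. With a $j$-frame $(v_{q,i})$ at each $q$, let $H_j$ be the time one map of
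\[
\sum_{q,i}\alpha_{q,i}\,\chi_q\,v_{q,i}\,.
\]
All the coefficients, for all $j$, are independent and uniform in $[-\theta,\theta]$. This field is admissible and $C\theta$-Lipschitz. It vanishes on $S_{j-1}$, so $|H_j(t)-t|\le C\theta d_j(t)$.

Fix $t\in\B$ and $a\in\R^n$. Put $t^0=t$, $t^j=H_j(t^{j-1})$ and $\rho_j=\rho_j(t)$. If $|H(t)-a|\le\eps$, then \eqref{inv} gives $|t^j-a|\le C\rho_{j+1}$ for every $j$. We claim that, conditionally on $H_1,\dots,H_{j-1}$, the $j$-th of these events has probability at most
\[
C\theta^{-j}(\rho_{j+1}/\rho_j)^j\,.
\]
If $d_j(t^{j-1})<\eps$, this is trivial, since $\rho_j\le C\rho_{j+1}$. Otherwise choose $q$ as above for the point $t^{j-1}$, so that $d_j(q)\asymp\rho_j$. Fix all the coefficients of $H_j$ except $\alpha_q\in[-\theta,\theta]^j$. By \eqref{ode}, the $\alpha_q$ which realize the event form a set of diameter at most $C\rho_{j+1}/\rho_j$. This proves the claim.

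Since $\prod_j(\rho_{j+1}/\rho_j)^j=\eps^n/J(t)$, the event $|H(t)-a|\le\eps$ has probability at most $C\theta^{-C}\eps^n/J(t)$. The density of $H(t)+z$ at $a$ is at most $C(\theta\eps)^{-n}$ times this probability.
\end{proof}

\section{Proof of the escape criterion}\label{s4}
Let $\Theta(t)$ be the infimum of $\int_\gamma|d\gamma|/V$ over the escaping curves issued from $t$. Then $D=D(P,\lambda)=\sup_{\mathcal E}V\Theta$.

\begin{proposition}\label{compare}~
\begin{enumerate}
\item[(a)] $D\le CR^C\big(A(\lambda P,\B)+\eps\big)$.
\item[(b)] If $f$ is Lipschitz and supported in $\mathcal E\cap\frac12\B$, and if $0<\theta\le1/R$, then
\[
\|e^{\lambda P}f\|\le C(\theta+\theta^{-C}D)\,\|e^{\lambda P}\nabla f\|\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Extend $\Theta$ by $0$ outside $\B$. It is Lipschitz, it vanishes on $\mathcal T$, and $|\nabla\Theta|\le1/V$. On $\B\setminus\mathcal T$ we have $e^{\lambda P}\le w$. So Lemma \ref{vol} gives
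\[
\|e^{\lambda P}\Theta\|\le A(\lambda P,\B)\,\|e^{\lambda P}\nabla\Theta\|\le CR^{n/2}A(\lambda P,\B)\,.
\]
Let $t\in\mathcal E$, and use Proposition \ref{random} with $\theta=1/R$. The map $H^{-1}$ sends escaping curves to escaping curves. By \eqref{inv},
\[
\Theta(t)\le C\Theta(H(t))\le C\Theta(H(t)+z)+C\eps/V(t)\,.
\]
At the point $H(t)+z$ we have $|P|\le\eps$, so $e^{\lambda P}\asymp w(t)$ there. Taking mean squares and using the bound on the density, we get $V(t)\Theta(t)\le CR^C\|e^{\lambda P}\Theta\|+C\eps$.

(b) On the support of $f$ we have $w=e^{\lambda P}$. Put $f_1(t)=\mathbb E\,f(t+z)$ and $f_2=\mathbb E\,(f_1\circ H)$. Then
\[
\|w(f-f_1)\|\le C\theta\eps\|w\nabla f\|\,,\qquad\|w\nabla f_1\|\le C\|w\nabla f\|\,.
\]
The flows join the identity to $H$ at speed $O(\theta)$, through maps which satisfy \eqref{inv}. Integrating $\nabla f_1$ along this isotopy and changing variables, we obtain
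\begin{equation}\label{close}
\|w(f-f_2)\|_{\B}\le C\theta\|w\nabla f\|\,.
\end{equation}
Next, by the Cauchy--Schwarz inequality and Proposition \ref{random},
\[
\mathbb E\,|\nabla f_1|(H(t))\le\mathbb E\,|\nabla f|(H(t)+z)\le C\theta^{-C}\,\frac{\|w\nabla f\|}{V(t)}\,,\qquad\forall t\in\B\,.
\]
The function $f_1$ vanishes on $\mathcal T$, and so does $f_2$. For an escaping curve $\gamma$ issued from $t$, it follows that
\[
|f_2(t)|\le C\int_\gamma\mathbb E\,|\nabla f_1|(H(\gamma))\,|d\gamma|\le C\theta^{-C}\|w\nabla f\|\int_\gamma\frac{|d\gamma|}V\,.
\]
Thus $w|f_2|\le C\theta^{-C}DJ^{-1/2}\|w\nabla f\|$ on $\mathcal E$. We conclude by Lemma \ref{vol}, \eqref{close} and the inequality $R\le1/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=\lambda^{-s}$. Since $\lambda r^{d+1}\le1$, replacing $\varphi_p$ by its Taylor polynomial changes the weight by a bounded factor. After rescaling,
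\begin{equation}\label{scale}
A\big(\lambda\varphi_p,B(t_0,\varrho r)\big)\asymp r\,A(\lambda P_{p,r,c}\,,\varrho\B)\,,\qquad0<\varrho\le1\,.
\end{equation}
Suppose that \eqref{sub} holds for some $\sigma>s$. Theorem \ref{freeze} gives $A(\lambda P_{p,r,c},\B)\le C\lambda^{s-\sigma}$, and Proposition \ref{compare} (a) gives $H(s)$.

Conversely, assume $H(s)$. The nonempty slabs in the definition of $A'$ for the potential $\lambda P_{p,r,0}$ on $\B$ are sets $\mathcal E$ attached to polynomials $P_{p,r,c}$ with $|c|\le2$. Apply Proposition \ref{compare} (b), with $\theta$ a small negative power of $\lambda$. We get $A'(\lambda P_{p,r,0},\frac12\B)\le\lambda^{-\eta'}$ for some $\eta'\in\,]0,1-s[$. Lemma \ref{window} and \eqref{scale} then give
\[
A\big(\lambda\varphi_p,B(t_0,r/4)\big)\le C\lambda^{-s-\eta'}\,.
\]
Theorem \ref{freeze}, with $s+\eta'/2$ in place of $s$, yields \eqref{sub} with $\sigma=s+\eta'$.
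\end{proof}

The condition $d\ge1/s$ was only used for the Taylor remainder. It can be dropped when the $\varphi_p$ are polynomials of degree at most $d$.

\section{Control of the complexity of the escaping curves}\label{s5}
We call $\int|d\gamma|/V$ the \emph{cost} of a path or of a tame curve.

\begin{proposition}\label{tame}
If two points are joined in $\B$ by a path of cost $m$, they lie on a tame curve in $\B$ of cost at most $CR^Cm$.
\end{proposition}

For the unweighted inner distance of a subanalytic set, results of this kind are due to Kurdyka and Orro \cite{KO}. We borrow their idea of visiting each piece of a finite decomposition only once.

\subsection{Two lemmas}
\begin{lemma}\label{expo}
Let $Y$ be compact and tame, and let $g_1,g_2$ be continuous tame functions on $Y$. Then the conclusions of {\rm(F1)} hold for $M=\{t\in Y\,;\ g_1\le e^{g_2}\}$.
\end{lemma}

\begin{proof}
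By Hardt's triviality theorem \cite{BPR}, the map $(g_2,g_1):Y\to\R^2$ is locally trivial outside an algebraic curve $\mathcal W$ of bounded degree. Put
\[
\Phi(y)=\max\{z\le e^y\,;\ (y,z)\in\mathcal W\}\,,
\]
with $\max\emptyset=-\infty$. This function is upper semicontinuous. By Rolle's theorem, the graph of the exponential meets $\mathcal W$ in boundedly many points. So $\Phi$ is tame, and $M_0=\{g_1\le\Phi(g_2)\}$ is a compact tame subset of $M$.

Consider a fiber $M^y=M\cap\{g_2=y\}$. For $\Phi(y)<z\le e^y$, the set $M^y\cap\{g_1\le z\}$ is a deformation retract of $M^y$, by local triviality. A decreasing intersection of nonempty compact connected sets is nonempty and connected. Hence each component of $M^y$ meets $M_0$ in a nonempty connected set.

For a component $M'$ of $M_0$, let $\widetilde M'$ be the union of the components of fibers which meet $M'$. These finitely many sets are connected and form a partition of $M$. They are closed, because a Hausdorff limit of compact connected sets is connected. So they are the components of $M$. To join two points of $\widetilde M'$, apply (F1) to their two fibers, which are tame, and to $M'$.
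\end{proof}

Let $\delta=d_j(q)>0$, let $v$ be a $j$-frame at $q$, and let $\Lambda$ be the affine space of codimension $j$ through $\widehat q$ orthogonal to the $v_i(\widehat q)$. For a small constant $c_2$, we call
\[
\mathcal S=\{t\in\B\,;\ \widehat t\in\Lambda\,,\ |\widehat t-\widehat q|\le c_2\delta\}
\]
a \emph{slice of level $j$} centered at $q$. The slice of level $0$ is $\B$. All slices are compact and tame.

\begin{lemma}\label{slice}~
\begin{enumerate}
\item[(a)] For $j\ge1$ there is an $8$-Lipschitz map $\pi:\overline B(\widehat q,2c_2\delta)\to\Lambda$ which fixes the points of $\Lambda$ and has the form $\pi(a)=e^{\alpha(a)\cdot v}a$, with $|\alpha(a)|\le2|a-\widehat q|/\delta$.
\item[(b)] For every slice $\mathcal S$ of level $j\ge0$ there is a tame finite set $F$ such that $\dist(\cdot,F)\le8d_{j+1}$ on $\mathcal S$. In particular, slices of level $n$ are finite.
\end{enumerate}
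\end{lemma}

\begin{proof}
(a) Let $l(a)\in\R^j$ have components $\delta^{-2}v_i(\widehat q)\cdot(a-\widehat q)$, so that $\Lambda=\{l=0\}$. By \eqref{ode}, the map $\alpha\mapsto\alpha-l(e^{\alpha\cdot v}a)$ is a $\frac12$-contraction on $\{|\alpha|\le c_1\}$. Its value at $0$ has norm at most $|a-\widehat q|/\delta$. If $4c_2\le c_1$, it has a unique fixed point $\alpha(a)$, which satisfies the stated bound. The maps $e^{\alpha\cdot v}$ are $2$-Lipschitz, so $\alpha(\cdot)$ is $4/\delta$-Lipschitz. Then $\pi$ is $8$-Lipschitz by \eqref{ode}.

(b) For $j=0$, take the projection of $S_0$ on $\R^n$. Let $j\ge1$. The ball $U=\overline B(\widehat q,16c_2\delta)$ does not meet $S_{j-1}$. In $U$ the $v_i$ are close to $v_i(\widehat q)$, so they span the tangent spaces of $S_j$, and these are transverse to $\Lambda$. The tame set $F'=\{\widehat q\}\cup(S_j\cap\Lambda\cap U)$ is thus finite. Let $t\in\mathcal S$. If $d_{j+1}(t)\ge c_2\delta$, then $|\widehat t-\widehat q|\le d_{j+1}(t)$. Otherwise let $a\in S_j$ be nearest to $\widehat t$. Then $\pi(a)\in F'$ and $|\pi(a)-\widehat t|\le8d_{j+1}(t)$. We take for $F$ the projection of $F'$.
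\end{proof}

\subsection{Proof of Proposition \ref{tame}}
We prove the statement for paths $\gamma$ contained in a slice $\mathcal S$ of level $j$, by descending induction on $j$. For $j=n$ the path is constant. Let $j<n$, and let $\ell>0$ be the length of $\gamma$.

\paragraph{Step 1: the region where motion is cheap.}
Let $Y$ be the set of points of $\mathcal S$ at distance at most $\ell$ from the origin of $\gamma$. Put
\[
g=\min(\rho_{j+1}/R\,,\ \ell)\,,\qquad M=\{t\in Y\,;\ g(t)\le mV(t)\}\,.
\]
The path meets $M$, because $\ell\le m\max_\gamma V$. Lemma \ref{expo} applies, with $g_1=g/(mJ^{1/2})$ and $g_2=4Rh$. So $M$ has boundedly many components, and two points of one component lie on a tame curve $\Gamma\subset M$. By (F2), Lemma \ref{slice} (b) and \eqref{log}, the cost of $\Gamma$ is at most
\[
m\int_\Gamma\Big(\frac1\ell+\frac R{\rho_{j+1}}\Big)|dt|\le CR^2m\,.
\]
Follow $\gamma$ until it first meets $M$. Replace by such a curve the portion of $\gamma$ which runs from there to its last visit to the same component. Continue in the same way from that last visit. Each component is used at most once. We are left with boundedly many subarcs $\beta$, each having its interior outside $M$ and at least one endpoint in $M$.

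\paragraph{Step 2: the remaining arcs.}
Let such an arc $\beta$ join $q$ to $q'\in M$. Then $\int_\beta|d\beta|/g\le\int_\beta|d\beta|/(mV)\le1$. Since $g$ is $C/R$-Lipschitz and $R$ is large, the length of $\beta$ satisfies
\begin{equation}\label{short}
|\beta|\le2g(q')\le4\rho_{j+1}(q)/R\,.
\end{equation}
If $d_{j+1}(q)<\eps$, then $V\asymp V(q')$ on the segment $[q,q']$. This segment has cost at most $Cg(q')/V(q')\le Cm$.

Otherwise, take a slice of level $j+1$ centered at $q$, with its map $\pi$. By \eqref{short}, the parameters $\alpha$ along $\beta$ are $O(1/R)$. So $\pi\circ\beta$ is a path from $q$ to $\pi(q')$ in this slice, and its cost is at most $Cm$ by \eqref{inv}. The induction hypothesis applies to it.

It remains to join $q'$ to $\pi(q')$. The trajectory of $\alpha(q')\cdot v$ joins them inside the set
\[
\{t\in\B\,;\ |t-q'|\le Cg(q')\,,\ V(t)\ge V(q')/C\}\,.
\]
By Lemma \ref{expo}, they lie on a tame curve in this set. By (F2), its cost is at most $Cg(q')/V(q')\le Cm$. The union of all the curves obtained is the required tame curve.\qed

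\section{The polynomial case}\label{s6}
\subsection{Proof of Theorem \ref{alg}}
Let $\mathbf a$ be the vector of coefficients of $\varphi$, and let $0<s<1$. We take $\eps$ as the independent parameter, so that $\lambda=\eps^{-1+o(1)}$. We put $N=4(n+3)$, so that $w=\lambda^{Nh}$.

\paragraph{Step 1: elimination of the integral.}
Let $\Gamma\subset\B$ be a tame curve. The derivative of $\log V$ along $\Gamma$ is a tame function. So there is a nonempty tame finite set $\Xi\subset\Gamma$ which cuts $\Gamma$ into arcs on which $V$ is monotone. Going from a point $y$ to the end of its arc at which $V$ is smaller, we find
\begin{equation}\label{cert1}
\dist(y,\Xi)/V(y)\le\int_\Gamma|dy|/V\,,\qquad\forall y\in\Gamma\,.
\end{equation}
Conversely, let $\Xi$ be any nonempty tame finite set. Since $V(t)/V(y)\le\lambda^C$, inequality \eqref{log}, with $\varrho$ a large negative power of $\lambda$, gives
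\begin{equation}\label{cert2}
\int_\Gamma\frac{V(t)}{V(y)}\,|dy|\le CR\,\sup_{y\in\Gamma}\Big(\dist(y,\Xi)\frac{V(t)}{V(y)}\Big)+\lambda^{-1}\,.
\end{equation}
A \emph{certificate} for $(P,\eps,t)$ is a pair $(\Gamma,\Xi)$, where $\Gamma\subset\B$ is a tame curve which contains $t$ and meets $\mathcal T$, and $\Xi$ is a nonempty tame finite set. The bounds on their complexity are fixed so as to include the curves of Proposition \ref{tame} and the sets $\Xi$ of \eqref{cert1}. By Hardt's theorem, connectedness is a semialgebraic condition in a semialgebraic family. So the certificates form a family which is semialgebraic over $\mathbb Q$. The functions
\[
F=\dist(y,\Xi)\,\big(J(t)/J(y)\big)^{1/2}\,,\qquad Q=N\big(h(t)-h(y)\big)\in[-2N,2N]
\]
are semialgebraic over $\mathbb Q$ in all the variables, including $\eps$.

Given conditions $\mathsf A$ and $\mathsf B$, we write $[\mathsf A\,;\mathsf B]$ for the following statement.
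\begin{quote}
For all $|p|\le\nu$, $|c|\le2$ and $r>0$ satisfying $\mathsf A$, with $P=P_{p,r,c}\in\mathcal P_d$, and for all $t\in\mathcal E$, there is a certificate such that $\mathsf B$ holds for all $y\in\Gamma$.
\end{quote}
We claim that $\sigma_+>s$ if and only if, for some $\nu,\eta>0$,
\begin{equation}\label{real}
\big[\,\eps^{s+\eta}\le r\le\eps^{s-\eta}\ ;\ F\le\eps^{\eta+Q}\,\big]\quad\text{holds for all small }\eps>0\,.
\end{equation}
Note that $\dist(y,\Xi)V(t)/V(y)=F\lambda^Q$. So \eqref{real} and \eqref{cert2} imply $H(s)$, hence $\sigma_+>s$. Conversely, assume \eqref{sub} with $\sigma>s$, and let $3\eta<\min(s,\sigma-s)$. Theorem \ref{freeze}, used with $s/2$, gives $A(\lambda P,\B)\le C\lambda^{-\sigma}/r\le\eps^{2\eta}$ for the $r$ in \eqref{real}. Proposition \ref{compare} (a), Proposition \ref{tame} and \eqref{cert1} then give \eqref{real}.

\paragraph{Step 2: passage to a valued field.}
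The only essential obstacle to semialgebraicity in \eqref{real} is the variable exponent $Q$. Let $\mathbb K=\R((\eps^\R))$ be the real closed field of Hahn series, in which $\eps$ is a positive infinitesimal. Let $\val$ and $\ac$ be the leading exponent and the leading coefficient, and let $\res$ be the constant term of a bounded element. Semialgebraic sets and functions extend to $\mathbb K$.

Fix real $\mathbf a,s,\nu$. We claim that \eqref{real} holds for some $\eta>0$ if and only if, for some $\eta>0$,
\begin{equation}\label{valued}
\big[\,|\val r-s|\le\eta\ ;\ \val F\ge\eta+\res Q\,\big]\quad\text{holds in }\mathbb K\,.
\end{equation}
To see this, take rational numbers $s_1<s<s_2$ and an integer $k\ge1$, and consider
\begin{equation}\label{sandwich}
\big[\,\eps^{s_2}\le r\le\eps^{s_1}\ ;\ F\le\eps^{(1+\lceil kQ\rceil)/k}\,\big]\,.
\end{equation}
Since $\lceil kQ\rceil$ takes finitely many values, this is a first order formula of ordered fields. By Tarski's theorem, it holds for all small real $\eps>0$ if and only if it holds in $\mathbb K$. Its last exponent lies between $Q+1/k$ and $Q+2/k$. So, over $\R$, \eqref{sandwich} holds for some $(s_1,s_2,k)$ if and only if \eqref{real} holds for some $\eta$. Over $\mathbb K$, it holds for some $(s_1,s_2,k)$ if and only if \eqref{valued} holds for some $\eta$. This proves the claim.

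\paragraph{Step 3: elimination of quantifiers.}
Pas \cite{Pas} proved that quantifiers over the field can be eliminated in the theory of henselian valued fields of residue characteristic zero with an angular component. In the resulting formula, the field variables occur only through $\val f$ and $\ac f$, for polynomials $f$ with integer coefficients. The order of $\mathbb K$ is expressed by $\ac>0$, and $\res$ is expressed through $\val$ and $\ac$.

Formula \eqref{valued} also identifies the value group with the residue field, both being $\R$. The elimination survives this identification. Indeed, let $\Psi$ be any formula of the real field. Treating separately the cases $f_i(x)=0$, the formula $\exists x\,\Psi(\val f_i(x),\ac f_i(x))$ is equivalent to
\[
\exists\alpha,\beta\ \Big(\Psi(\alpha,\beta)\ \wedge\ \exists x\bigwedge_i\big(\val f_i(x)=\alpha_i\,\wedge\,\ac f_i(x)=\beta_i\big)\Big)\,,
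\]
and the theorem of Pas applies to the inner formula.

By induction, \eqref{valued} is equivalent to a formula of the real field in $s$, $\eta$ and finitely many $\val f_i(\mathbf a,\nu,\eps)$ and $\ac f_i(\mathbf a,\nu,\eps)$. These are the order and the lowest coefficient of polynomials in $\eps$, so they are semialgebraic over $\mathbb Q$ in $(\mathbf a,\nu)$. Projecting out $\nu$ and $\eta$, we find that
\[
\{(\mathbf a,s)\,;\ 0<s<1\,,\ \sigma_+(\mathbf a)>s\}
\]
is semialgebraic over $\mathbb Q$. Hence so is the graph of $\sigma_+$.

\paragraph{Step 4: effectivity.}
For a given family of sets and a given integer $C$, the properties in Theorem \ref{HYth} form a first order statement. So a suitable family can be found by enumeration and Tarski's algorithm. The complexity bounds of Section \ref{s5} and Step 1 come from finitely many uses of quantifier elimination, cylindrical decomposition, Hardt's theorem and Rolle's theorem, all of which are effective \cite{BPR}. The analytic constants enter the sets considered only as real parameters, and do not affect these bounds. Finally, the elimination of Pas is effective, because his theory is recursively axiomatized.\qed

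\subsection{An example which is not a tube}
The uniformity in $p$ is an essential part of our criteria. For integers $a,b\ge1$, take
\[
\varphi(t_1,t_2,x)=t_2^3-x^{2a}t_2+x^bt_1\,.
\]
Each frozen tube is subelliptic, and it is even elliptic when $x\ne0$. Nevertheless
\begin{equation}\label{ex}
\sigma_+=\max\Big(0,\ \min\Big(\frac13\,,\,1-\frac b{3a}\Big)\Big)\,.
\end{equation}
In particular, every rational number in $[0,\frac13]$ is an optimal exponent for $n=2$.

To check \eqref{ex}, apply Theorem \ref{freeze} with $s$ small and with squares in place of balls. The variables separate, and $A^{-2}=\lambda^2x^{2b}+C\lambda^{2s}+\lambda^{2/3}E$. Here $E$ is the lowest Dirichlet eigenvalue of the Witten Laplacian of $\tau^3-\Lambda\tau$ on the rescaled interval, with $\tau=\lambda^{1/3}t_2$ and $\Lambda=\lambda^{2/3}x^{2a}$.

On the whole line this operator has compact resolvent and no kernel. So $E\ge1/C$ for $\Lambda\le1$. For $\Lambda\ge1$ we have $\lambda|x|^b\ge\lambda^{1-b/3a}$. This gives the lower bound in \eqref{ex}. For the upper bound take $t_0=0$. The choice $x=0$ gives $\sigma_+\le\frac13$. For $\Lambda=\lambda^\delta$ with $\delta$ small, a cutoff around the local maximum shows that $E=O(\lambda^{-\infty})$, while $\lambda|x|^b=\lambda^{1-b/3a+b\delta/2a}$. We then let $\delta$ and $s$ tend to $0$.

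\section{The Journ\'e--Tr\'epreau loss is the largest one}\label{s7}
We prove Theorem \ref{loss}. Clearly (iii) implies (ii).

\subsection{Necessity of the condition}
This is the classical argument with peak functions. Suppose that $b=\max_K\varphi(\cdot,x_0)$ is not attained on $\pa K$; a minimum is treated in the same way. Let $K'=K\times[x_0-\nu,x_0+\nu]\subset B\times I$. For small $\delta>0$, the function $F=(Z-x_0+i(b+\delta))^{-1}$ is a smooth solution of $LF=0$ near $K'$. It is bounded on $\pa K'$ independently of $\delta$, while $\max_{K'}|F|\ge1/\delta$.

Fix such a $\delta$, and normalize $F$ by $\max_{K'}|F|=1$. Let $\chi$ be supported in the interior of $K'$ and equal to $1$ near $K'\cap\{|F|=1\}$. For $u_k=\chi F^k$, the norms $\|Lu_k\|_{H^m}$ decay exponentially. But $\|u_k\|_{H^{-m}}\ge\|u_k\|^2/\|u_k\|_{H^m}$ is bounded below by a power of $k$. So (ii) implies (i).

\subsection{The estimate}
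Assume (i). Extend $\varphi$ to a function in $C_0^\infty(\R^{n+1})$. Let $u$ be supported in $B'\times I'\Subset B\times I$, and put
\[
\mathcal Cu(t,z)=\frac1{2\pi i}\int\frac{u(t,x')\,\pa_xZ(t,x')}{Z(t,x')-z}\,dx'\,,\qquad U_\delta(t,x)=\mathcal Cu(t,Z(t,x)+i\delta)\,.
\]
As in \eqref{commute}, $\pa_{t_j}\mathcal Cu=\mathcal CL_ju$ when $z\notin Z(t,\R)$. By the Plemelj formula, $u=U_{+0}-U_{-0}$. We first show that, for every $\rho>(n-1)/4$ and small $\delta\ne0$,
\begin{equation}\label{cauchy}
\|U_\delta\|_{L^2(B'\times I)}\le C|\delta|^{-\rho}\|Lu\|\,.
\end{equation}
We treat $\delta>0$. For $\delta<0$ one uses minima instead of maxima. Fix $(t,x)\in B'\times I$, and put $\phi=\varphi(\cdot,x)$, $b=\phi(t)$ and $z=Z(t,x)+i\delta$. For $t'$ in $O=\{\phi>b-\delta/2\}$ we have $|Z(t',x')-z|\ge(\delta+|x-x'|)/C$. So $f=\mathcal Cu(\cdot,z)$ is smooth on $O$, it vanishes outside $B'$, and
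\[
|\nabla f|\le CG(\cdot,x)\,,\qquad\text{where}\quad G(t',x)=\int\frac{|Lu(t',x')|}{\delta+|x-x'|}\,dx'\,.
\]
Note that $\|G\|_{L^2(\R^n\times I)}\le C|\log\delta|\,\|Lu\|$.

\paragraph{Step 1: a short escaping curve.}
By (i), the component of $t$ in $B\cap\{\phi>b-\delta/8\}$ is not relatively compact in $B$. So it contains a path from $t$ to a point at a fixed positive distance from $B'$.

Fix a large integer $k$. Cover $B$ by $O(\delta^{-n/k})$ closed cubes $\mathcal Q$, on each of which $\phi$ is within $\delta/16$ of a polynomial $P_{\mathcal Q}$ of degree less than $k$. The sets $\mathcal Q\cap\{P_{\mathcal Q}\ge b-3\delta/16\}$ cover the path and lie in $\{\phi\ge b-\delta/4\}$. Apply (F1) and (F2) to these sets, using each of their components at most once. We obtain a path $\gamma$ in $\{\phi\ge b-\delta/4\}$, with the same endpoints, of length at most $C_k\delta^{-n/k}$.

\paragraph{Step 2: thickening of the curve.}
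Let $r=c\,\delta^{1/2}$, with $c$ small. For $q\in\gamma$ put
\[
\Omega_q=\{y\,;\ |y-q|<r\,,\ \nabla\phi(q)\cdot(y-q)>-r^2\}\,.
\]
This set is convex, it contains $q$ and half of the ball $B(q,r)$, and it lies in $O$ by Taylor's formula. Write $\nabla\phi(q)=|\nabla\phi(q)|\,e$ with $|e|=1$. If $|q-q'|\le c'r$ and $c'$ is small, then $\Omega_q\cap\Omega_{q'}$ contains the ball $B(q+2c're,c'r)$. Indeed, on this ball $\nabla\phi(q)\cdot(y-q')\ge0$, and $|\nabla\phi(q)-\nabla\phi(q')|\le Cc'r$.

Choose a chain $q_0=t,q_1,\dots,q_M$ of points of $\gamma$, ending at its endpoint, with steps at most $c'r$ and with $M$ minimal. Then $M\le C_k\delta^{-n/k}/r$. By minimality, nonconsecutive points are more than $c'r$ apart, so the sets $\Omega_{q_i}$ have bounded overlap. Let $f_i$ be the mean of $f$ on $\Omega_{q_i}$, so that $f_M=0$. The Poincar\'e inequality for convex sets gives
\[
|f_i-f_{i+1}|\le Cr^{1-n/2}\,\|G(\cdot,x)\|_{\Omega_{q_i}\cup\Omega_{q_{i+1}}}\,.
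\]
By the Cauchy--Schwarz inequality,
\[
|f_0|\le Cr^{1-n/2}M^{1/2}\|G(\cdot,x)\|\le C_k\,\delta^{-\frac{n-1}4-\frac n{2k}}\|G(\cdot,x)\|\,.
\]
The convexity of $\Omega_t$ also gives
\[
|f(t)-f_0|\le C\int_{|y-t|<r}G(y,x)\,|y-t|^{1-n}\,dy\,.
\]
Since $f(t)=U_\delta(t,x)$, we obtain \eqref{cauchy} by taking $L^2$ norms in $(t,x)$ and choosing $k$ large.

\paragraph{Step 3: boundary values.}
Let $\mathcal M=-i(\pa_xZ)^{-1}\pa_x$. Since $\mathcal Cu$ is holomorphic in $z$, we have $\pa_\delta U_\delta=-\mathcal MU_\delta$. For an integer $m>\rho$, Taylor's formula gives
\[
U_{+0}=\sum_{j<m}\frac{\delta^j}{j!}\,\mathcal M^jU_\delta+\frac{\mathcal M^m}{(m-1)!}\int_0^\delta\tau^{m-1}U_\tau\,d\tau\,,
\]
and there is a similar formula for $U_{-0}$. Let $\chi\in C_0^\infty(I)$ be equal to $1$ on $I'$, and let $E_\delta$ be the Fourier projection on $\{|\xi|\le1/\delta\}$. By transposition, $E_\delta\chi\mathcal M^j$ has norm $O(\delta^{-j})$ from $L^2(I)$ to $L^2(\R)$. Hence \eqref{cauchy} gives $\|E_\delta u\|\le C\delta^{-\rho}\|Lu\|$. Summing over dyadic $\delta$, we get
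\[
\|u\|_{H^{-\rho'}}\le\|\langle D_x\rangle^{-\rho'}u\|\le C\|Lu\|\,,\qquad\forall\rho'>\rho\,.
\]
This proves (iii).\qed

\subsection{Final remarks}
We do not know whether (iii) always holds with $\rho=(n-1)/4$. Theorems \ref{main} and \ref{alg} determine $\sigma_+$, but do not say whether it is attained; for this one has to return to \eqref{fr}. It would also be natural to treat the higher degrees of the complex of \cite{Tre}. Our proof of Lemma \ref{window} uses truncations, and so applies only to functions.

\appendix
\section{Construction of the frames}
We prove Lemma \ref{frame}. The extension argument is that of Mostowski and Parusi\'nski \cite{Mo,Par}. We include it because we need constants which are uniform in $(P,\eps)$.

Let $k\ge1$, and let $v$ be an $\ell$-Lipschitz field on $\R^{n+1}$ which is tangent to $\mathring S_0,\dots,\mathring S_{k-1}$. We claim that $\widetilde v(a)=\Pi_av(a)$ is $C\ell$-Lipschitz on $S_k$. For $a\in\mathring S_k$, the sequence of Theorem \ref{HYth} ends at a point $a^M\in S_0$, where $v$ vanishes. Since $v(a^m)=\Pi_{a^m}v(a^m)$ for $m\ge1$,
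\[
v(a)=\sum_{m=0}^{M-1}\Pi_{a^1}\cdots\Pi_{a^m}\big(v(a^m)-v(a^{m+1})\big)\,.
\]
Moreover $|v(a^m)-v(a^{m+1})|\le2\ell|a-a^{m+1}|$. So \eqref{m1} gives $|\widetilde v-v|\le C\ell\dist(\cdot,S_{k-1})$ on $S_k$. This proves the claim for pairs $a,b$ with $|a-b|\ge\dist(a,S_{k-1})$. For the other pairs, both points are in $\mathring S_k$, and \eqref{m2} gives $|(\Pi_a-\Pi_b)v(a)|\le C\ell|a-b|$. The claim follows.

We can extend $\widetilde v$ to a $C\ell$-Lipschitz field on $\R^{n+1}$ and repeat the operation. Starting from a field $v$ which vanishes on $S_{j-1}$, and taking $k=j,\dots,n$ in turn, we obtain an admissible $C\ell$-Lipschitz field. It vanishes on $S_{j-1}$, and it equals $v$ at the points of $\mathring S_j$ where $v$ was already tangent.

We now argue by descending induction on $j$, with $\delta=d_j(q)$ and a small constant $c$. Suppose first that $d_{j+1}(q)\le c\delta$, which is always the case for $j=n$. A point $a\in S_j$ nearest to $\widehat q$ then lies in $\mathring S_j$. Let $(e_i)$ be an orthonormal basis of $T_a\mathring S_j$, and apply the construction to the fields $\dist(\cdot,S_{j-1})\,e_i$. The resulting fields take the values $\delta(e_i+O(c))$ at $\widehat q$. The Gram--Schmidt process turns them into a $j$-frame.

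If $d_{j+1}(q)>c\delta$, take $j$ of the fields of a $(j+1)$-frame at $q$, and multiply them by $\delta/d_{j+1}(q)\le1/c$.\qed

\begin{thebibliography}{99}
\bibitem{BCT} M.S. Baouendi, C.H. Chang and F. Tr\`eves. Microlocal hypo-analyticity and extension of CR functions. J. Differential Geom. 18 (1983), 331--391.
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy. \emph{Algorithms in real algebraic geometry}. Second edition, Springer, 2006.
\bibitem{CH} P. Cordaro and J. Hounie. Local solvability for top degree forms in a class of systems of vector fields. Amer. J. Math. 121 (1999), 487--495.
\bibitem{De} M. Derridj. Subelliptic estimates for some systems of complex vector fields. In \emph{Hyperbolic problems and regularity questions}, Birkh\"auser, 2007.
\bibitem{DH} M. Derridj and B. Helffer. Subelliptic estimates for some systems of complex vector fields: quasihomogeneous case. Trans. Amer. Math. Soc. 361 (2009), 2607--2630.
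\bibitem{DH2} M. Derridj and B. Helffer. On the subellipticity of some hypoelliptic quasihomogeneous systems of complex vector fields. In \emph{Complex analysis}, Trends Math., Birkh\"auser, 2010.
\bibitem{HY} I. Halupczok and Y. Yin. Lipschitz stratifications in power-bounded o-minimal fields. arXiv:1509.02376.
\bibitem{HNi} B. Helffer and F. Nier. \emph{Hypoelliptic estimates and spectral theory for Fokker--Planck operators and Witten Laplacians}. Lecture Notes in Math. 1862, Springer, 2005.
\bibitem{HNo} B. Helffer and J. Nourrigat. \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}. Progr. Math. 58, Birkh\"auser, 1985.
\bibitem{Ho} L. H\"ormander. \emph{The analysis of linear partial differential operators IV}. Springer, 1985.
\bibitem{JT} J.-L. Journ\'e and J.-M. Tr\'epreau. Hypoellipticit\'e sans sous-ellipticit\'e: le cas des syst\`emes de $n$ champs de vecteurs complexes en $(n+1)$ variables. S\'eminaire \'Equations aux d\'eriv\'ees partielles, \'Ecole polytechnique, 2005--2006.
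\bibitem{KO} K. Kurdyka and P. Orro. Distance g\'eod\'esique sur un sous-analytique. Rev. Mat. Univ. Complut. Madrid 10 (1997), 173--182.
\bibitem{Ma} H.-M. Maire. Hypoelliptic overdetermined systems of partial differential equations. Comm. Partial Differential Equations 5 (1980), 331--380.
\bibitem{Mo} T. Mostowski. Lipschitz equisingularity. Dissertationes Math. 243 (1985).
\bibitem{Par} A. Parusi\'nski. Lipschitz properties of semi-analytic sets. Ann. Inst. Fourier 38 (1988), 189--213.
\bibitem{Pas} J. Pas. Uniform $p$-adic cell decomposition and local zeta functions. J. Reine Angew. Math. 399 (1989), 137--172.
\bibitem{Tre} F. Tr\`eves. Study of a model in the theory of complexes of pseudodifferential operators. Ann. of Math. 104 (1976), 269--324.
\bibitem{YC} Y. Yomdin and G. Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Math. 1834, Springer, 2004.
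\end{thebibliography}

\end{document}
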